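# The rate of exponential decay in the planar random-field Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that boundary influence in the two-dimensional random-field Ising model with weak Gaussian disorder of strength $\varepsilon$ decays exponentially on the length scale $\exp(C\varepsilon^{-4/3})$, at every temperature. The best previous bound was $\exp(\exp(C\varepsilon^{-2}))$. We prove a matching lower bound on the decay length at zero temperature. This answers a question of Ding and Wirth. The upper bound holds for all finite-range ferromagnetic interactions, for which only power-law decay was known in general.

## 1. Introduction

Let $J_{uv}=J_{vu}\ge0$ be couplings on $\mathbb Z^2$ that vanish for $|u-v|>R$, where $R\ge1$, and satisfy $\sum_vJ_{uv}\le J$. The external field is $h=\eta+\varepsilon g$, where $\eta:\mathbb Z^2\to\mathbb R$ is deterministic and the $g_v$ are independent standard Gaussians. For a finite set $\Omega$, and spins $\sigma_v=\pm1$ prescribed outside $\Omega$, put
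$$H_h(\sigma)=\sum_{\{u,v\}\cap\Omega\ne\emptyset}J_{uv}|\sigma_u-\sigma_v|-\sum_{v\in\Omega}h_v\sigma_v .$$
Since $|\sigma_u-\sigma_v|=1-\sigma_u\sigma_v$, this is the usual Ising Hamiltonian up to a constant.

Let $\langle\cdot\rangle^\pm_\Omega$ be the Gibbs averages with plus and minus boundary conditions at inverse temperature $\beta\in(0,\infty]$. By monotonicity,
$$D_\Omega(v;h)=\langle\sigma_v\rangle_\Omega^+-\langle\sigma_v\rangle_\Omega^-$$
is nonnegative and decreases as $\Omega$ grows. With $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$, define
$$m(L)=\tfrac12\,\mathbb E D_{\Lambda_L}(0;h),\qquad \xi=\inf\{\zeta>0:\ m(L)\le e^{-L/\zeta}\text{ for all large }L\}.$$

### Previous results

Aizenman and Wehr [AW] proved that $m(L)\to0$. Aizenman and Peled [AP] proved power-law decay for finite-range interactions. Ding and Xia [DX] and Aizenman, Harel and Peled [AHP] proved exponential decay. Their proofs use the tortuosity of planar curves and are limited to nearest-neighbour interactions. For that model with unit couplings, the best known bound on the decay length is Bar-Nir's [BN]:
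$$\xi\le\exp(\exp(C\varepsilon^{-2})).$$

Ding and Wirth [DW] studied a different length, the first $L$ at which $m(L)$ falls below a fixed constant. They showed that it is $\exp(\Theta(\varepsilon^{-4/3}))$ at zero temperature. Their lower bound was extended to low temperatures in [DZ] and to all subcritical temperatures in [DHX]. They asked [DW, Remark 1.5] whether the length governing exponential decay has the same scaling. The order of the correlation length had also been asked for in [AHP].

### New results

**Theorem 1.** There is $C=C(R)$ such that, for all couplings as above, all $\eta$, all $\varepsilon>0$ and all $\beta\in(0,\infty]$,
$$m(L)\le 2e^{-L/L_*}\quad\text{for every }L\ge1,\qquad L_*=\exp\big(C(1+J/\varepsilon)^{4/3}\big).$$

**Theorem 2.** For unit nearest-neighbour couplings, $\eta=0$, $\beta=\infty$ and small $\varepsilon$, we have $\xi\ge\exp(c\varepsilon^{-4/3})$ with an absolute constant $c>0$. Consequently,
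$$\xi=\exp\big(\Theta(\varepsilon^{-4/3})\big).$$

At positive subcritical temperatures, [DHX] shows that the exponent $4/3$ in Theorem 1 cannot be lowered. Our lower bound on the asymptotic length $\xi$ is for zero temperature only.

### Method

The Hamiltonian is a total variation functional, as in the work of Chatterjee and Ghoshal [CG] on total variation denoising. They derive a pointwise min–max formula by testing a minimiser on the intersection of an arbitrary set with a level set, so that only a boundary count remains. They also use the lattice inequality for total variation, and they replace order constraints by the one-sided "nearly isotonic" penalty of [THT].

Our proof has similar features. We take two copies $z,z'$ of the system, with opposite boundary conditions and a penalty on $(z-z')_+$. We exchange the copies on the intersection of the level set $\{z>z'\}$ with the interior of a random Koch curve. The main estimate, Proposition 5, says that multiplying the penalty by $K$ multiplies its optimal cost by only $O(\log K)$, up to a small error. The error is proportional to the boundary influence itself. The estimate therefore remains useful however small that influence is, which is the obstacle identified in [DW].

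Several other ingredients have precedents. Triangular bumps at many scales appear in [DW], and comparison of disagreement at shifted fields appears in [DX]. The surface tension identity in Section 5 is from [AP]. The sequential coupling in Section 2 is related to [GRST], and the use of submodularity follows [Top].

In Sections 2–5, constants $C$ depend only on $R$. We assume $\beta<\infty$ there. The case $\beta=\infty$ follows by a limit, since finite-volume ground states are almost surely unique.

## 2. Two copies with an order penalty

Fix an integer $L$, and let $\Omega=\Lambda_{10L}\setminus\Lambda_L$. We call $\Lambda_L$ the *hole*. Let $F^\pm(h)$ be the free energies $-\beta^{-1}\log Z$ with constant boundary conditions. Let $F^{+-}$ have plus outside $\Lambda_{10L}$ and minus in the hole, and let $F^{-+}$ have the reverse. Put
$$T=F^{+-}+F^{-+}-F^+-F^-,\qquad d(v)=\mathbb E D_\Omega(v;h).$$

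### States

We first write the free energy as a minimum over a lattice. Order the sites of $\Omega$, and take independent uniform variables $Y_v\in[0,1]$. A *state* $x$ consists of:

- boundary values $x_v=\pm1$ for $v\notin\Omega$;
- for each $v\in\Omega$, a measurable function $q_v\in[0,1]$ of $(Y_u)_{u<v}$.

Its spin at $v\in\Omega$ is $x_v=+1$ if $Y_v<q_v$, and $x_v=-1$ otherwise. Its energy is
$$\mathcal E_h(x)=\mathbb E_Y\Big[H_h(x)+\beta^{-1}\sum_{v\in\Omega}\big(q_v\log q_v+(1-q_v)\log(1-q_v)\big)\Big].$$

The expectation of the last sum is $-\sum_v\mathrm{Ent}(x_v\mid Y_u,\,u<v)$. This is at least $-\mathrm{Ent}(x)$, with equality if each $q_v$ depends only on earlier spins. Every law on spins can be sampled in that way. By the Gibbs variational principle, the minimum of $\mathcal E_h$ for given boundary values is the free energy, and the spins of every minimiser have the Gibbs law.

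Define order, $\wedge$ and $\vee$ pointwise on the functions $q_v$ and on the boundary values. They induce the same operations on spins. Write $a\cdot f=\sum_{v\in\Omega}a_v\mathbb E_Yf_v$.

**Lemma 3.** Let $x,y$ be states. For every field $a\ge0$,
$$\mathcal E_h(x\wedge y)+\mathcal E_{h+a}(x\vee y)+a\cdot(x-y)_+\le\mathcal E_h(x)+\mathcal E_{h+a}(y).\tag{1}$$
For $U\subset\mathbb Z^2$, let $(x^U,y^U)$ equal $(x\wedge y,x\vee y)$ on $U$ and $(x,y)$ elsewhere. Then
$$\mathcal E_h(x^U)+\mathcal E_h(y^U)\le\mathcal E_h(x)+\mathcal E_h(y)+2\sum_{u\in U,\,v\notin U}J_{uv}\,\mathbb E_Y(x_u-y_u)_+.\tag{2}$$

*Proof.* Sorting two states at a site preserves the sum of their entropy terms and the sum of their $h$-terms. Sorting at both ends of an edge does not increase the sum of the edge terms. Together with $x\vee y=y+(x-y)_+$, this gives (1). In (2), only edges leaving $U$ remain to be considered, and each of the two spins at $u\in U$ changes by $(x_u-y_u)_+$. ∎

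By (1), $T\ge0$, and there are minimisers $x_h^+\ge x_h^-$ for the two constant boundary conditions. Also by (1), every state $x$ satisfies
$$\begin{aligned}
\mathcal E_h(x\wedge x_h^+)&\le\mathcal E_{h+a}(x)+F^+(h)-F^+(h+a),\\
\mathcal E_{h+a}(x\vee x_{h+a}^-)&\le\mathcal E_h(x)+F^-(h+a)-F^-(h).
\end{aligned}\tag{3}$$
The two free energy differences in (3) add up to
$$\delta(h,a)=\int_0^1\sum_va_vD_\Omega(v;h+ra)\,dr\ \ge0.$$

### Capacity

Write $\mathrm{ex}(x,y)=\mathcal E_h(x)+\mathcal E_h(y)-F^+(h)-F^-(h)$. For a *penalty* $p:\Omega\to[0,\infty)$, define
$$\mathcal C(p)=\inf_{z,z'}\big\{\mathrm{ex}(z,z')+p\cdot(z-z')_+\big\},$$
where $z$ has plus and $z'$ has minus boundary values.

The function $\mathcal C$ is nonnegative, increasing and concave in $p$. It is also subadditive: given pairs $(z_1,z_1')$ and $(z_2,z_2')$ for two penalties, use $(z_1\wedge z_2,\,z_1'\vee z_2')$ and (1). Testing with $(x_h^+,x_h^-)$ gives
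$$\mathbb E\,\mathcal C(p)\le p\cdot d.\tag{4}$$

## 3. Partially prescribed interfaces

Fix $\kappa\in(0,1]$. An *assignment* $\pi$ labels some sites of $\Omega$ "in" and some others "out". One assignment *refines* another if it keeps all the labels of the other.

Consider quadruples of states $\Theta=(z,z',\rho,\rho')$ with respective boundary conditions $+$, $-$, $+-$ and $-+$. Call $\Theta$ *feasible* for $\pi$ if
$$\rho\ge z,\ \ \rho'\le z'\ \text{ at out sites};\qquad \rho\le z',\ \ \rho'\ge z\ \text{ at in sites}.$$
Define
$$\Psi_h(\Theta)=\mathrm{ex}(z,z')+\kappa\,\mathrm{ex}(\rho,\rho'),\qquad V_\pi(h)=\inf_{\Theta\text{ feasible}}\Psi_h(\Theta).$$
Since $\mathrm{ex}(\rho,\rho')\ge T\ge0$, we have $V_\pi\ge0$. Refining $\pi$ increases $V_\pi$.

Feasible quadruples are closed under $\wedge$ and $\vee$. So (1) gives the following *join bound*: the excess $\Psi_h-V_\pi(h)$ of a join of feasible quadruples is at most the sum of their excesses.

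In particular, minimisers exist. Take $\Theta_i$ with excess at most $2^{-i}$. By the join bound and bounded convergence, $\limsup_i\Theta_i$ has excess zero.

Both $V_\pi$ and $\mathcal C(p)$ are continuous in $h$, being differences of finite concave functions. Both are even in $h$, as is $D_\Omega$. This follows from the spin flip $(z,z',\rho,\rho')\mapsto(-z',-z,-\rho',-\rho)$, implemented by $q\mapsto1-q$ and $Y\mapsto1-Y$.

Suppose that $\Lambda_L\subset U\subset\Lambda_{10L}$, and that $p\ge1$ at every site of $U$ coupled to $U^c$. Taking $(\rho,\rho')=(z^U,z'^U)$ in (2) gives
$$T\le2\,\mathcal C(Jp),\qquad V_\pi\le2\,\mathcal C(\kappa Jp),\tag{5}$$
provided that the in sites of $\pi$ lie in $U$ and its out sites lie in $U^c$.

The next lemma goes in the opposite direction. If it costs little to prescribe on which side of the interface certain blocks lie, then those blocks have small capacity.

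**Lemma 4.** Let $\pi$ be an assignment and let $w>0$. Let $A_j\subset\Omega$, $j\in S$, be disjoint nonempty sets with $w^2|A_j|\le\varepsilon^2$, and let $\mathcal A$ be their union. Suppose that for each $j$ there are assignments $\pi_j^0,\pi_j^1$ such that:

- both $\pi$ and $\pi_j^1$ refine $\pi_j^0$;
- one of $\pi,\pi_j^1$ labels all of $A_j$ in, and the other labels all of $A_j$ out.

Put $G_j=V_\pi+V_{\pi_j^1}-2V_{\pi_j^0}\ge0$. Then, for every $s\ge0$,
$$\mathbb E\,\mathcal C(s1_{\mathcal A})\le4\,\mathbb EV_\pi+Cw\,1_{\mathcal A}\cdot d+\frac{Cs}{\kappa w}\sum_{j\in S}\mathbb EG_j .$$

*Proof.* Fix $h$ and put $a_j=w1_{A_j}$. Choose the following minimisers:

- $\Theta$ for $\pi$ at $h$;
- $\tilde\Theta_j$ for $\pi_j^1$ at $h+a_j$;
- $\hat\Theta_j$ for $\pi$ at $h+2a_j$.

By (3) with $a=0$, we may replace each component of $\Theta$ by its minimum with $x_h^+$. Thus $z\le x_h^+$.

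*Step 1: one block.* All three quadruples, and their meets and joins, are feasible for $\pi_j^0$. Apply (1) to each component of the pair $\Theta,\tilde\Theta_j$, with weights $1,1,\kappa,\kappa$. This gives
$$G_j(h)+G_j(h+a_j)\ge\kappa\,a_j\cdot\big[(\rho-\tilde\rho_j)_++(\rho'-\tilde\rho_j')_+\big]\ge\kappa\,a_j\cdot(z-\tilde z_j')_+ .$$
For the last inequality, if $\pi$ labels $A_j$ out, then $\rho\ge z$ and $\tilde\rho_j\le\tilde z_j'$ on $A_j$. Otherwise the same inequalities hold for $\rho'$ and $\tilde\rho_j'$.

Applying (1) to the pair $\tilde\Theta_j,\hat\Theta_j$ likewise gives
$$G_j(h+a_j)+G_j(h+2a_j)\ge a_j\cdot(\tilde z_j'-\hat z_j')_+ .$$
Therefore
$$\kappa\,a_j\cdot(z-\hat z_j')_+\le2\sum_{i=0}^2G_j(h+ia_j).\tag{6}$$

*Step 2: all blocks at once.* The quadruple $\hat\Theta_j\wedge x_h^+$ is feasible for $\pi$. Apply the first line of (3) to it. Then compare $\hat\Theta_j$ with the feasible quadruple $\Theta\vee x^-_{h+2a_j}$, and apply the second line of (3). The total weight is $2+2\kappa\le4$, so
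$$\Psi_h(\hat\Theta_j\wedge x_h^+)\le V_\pi(h)+4\delta(h,2a_j).$$

Let $S'\subset S$. Form the join of $\Theta$ and all the $\hat\Theta_j\wedge x_h^+$ with $j\in S'$, and let $y$ be its second component. By the join bound,
$$\mathcal E_h(y)-F^-(h)\le V_\pi(h)+4\sum_{j\in S'}\delta(h,2a_j).$$
Also $\mathcal E_h(z)-F^+(h)\le V_\pi(h)$. Since $z\le x_h^+$, we have $(z-y)_+\le(z-\hat z_j')_+$ for $j\in S'$. Testing the capacity with $(z,y)$ and using (6), we get
$$\mathcal C\Big(s\sum_{j\in S'}1_{A_j}\Big)\le2V_\pi(h)+\sum_{j\in S'}\Big[4\delta(h,2a_j)+\frac{2s}{\kappa w}\sum_{i=0}^2G_j(h+ia_j)\Big].\tag{7}$$
This holds for every $h$ and every $S'$. Each summand shifts the field on only one block.

*Step 3: averaging.* Let $Z_j=|A_j|^{-1/2}\sum_{v\in A_j}g_v$. For $0\le r\le2$, adding $ra_j$ to $h$ shifts $Z_j$ by some $b\in[0,2]$ and leaves the orthogonal part of $g$ unchanged. Hence, for $f\ge0$,
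$$\mathbb E\big[1_{Z_j\le0}f(h+ra_j)\big]=\mathbb E\big[1_{Z_j\le b}\,e^{bZ_j-b^2/2}f(h)\big]\le e^2\,\mathbb Ef(h).$$
Take $S'=\{j:Z_j\le0\}$ in (7), and use this bound for $f=G_j$ and $f=D_\Omega(v;\cdot)$. For the remaining blocks, apply the same argument to $-h$ and use evenness. Subadditivity of $\mathcal C$ completes the proof. ∎

## 4. The multiscale inequality

Let $N\ge N_0(R)$ be a large integer. Put $\alpha=N^{-1/2}$, and assume $L\ge5^N$.

### A random Koch curve

Identify $\mathbb R^2$ with $\mathbb C$, and put $\lambda=1/(2+2\cos\alpha)\in[0.25,0.251]$. Let $\gamma_0$ be the boundary of $[-5L,5L]^2$.

To obtain $\gamma_{k+1}$ from $\gamma_k$, toss a fair coin $\omega=\pm1$ for each side $[a,b]$. Replace that side by the polygonal path through the points
$$a+(b-a)\,t,\qquad t=0,\quad\lambda,\quad\tfrac12+\mathrm i\,\omega\lambda\sin\alpha,\quad1-\lambda,\quad1.$$
All coins are independent of each other and of $h$.

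The polygon $\gamma_k$ has $n_k=4^{k+1}$ sides, each of length $\ell_k=10L\lambda^k$. Since $4\lambda=\cos^{-2}(\alpha/2)$, its length lies in $[40L,80L]$ for $k\le N$. Parametrise it at constant speed by $[0,1)$.

Put $W_k=\alpha\ell_k$. Then $W_k\ge100R$ for $k\le N$. Since $\|\gamma_{k+1}-\gamma_k\|_\infty\le\lambda W_k$,
$$\|\gamma_N-\gamma_k\|_\infty\le0.34\,W_k,\qquad\|\gamma_N-\gamma_{k+1}\|_\infty\le0.09\,W_k.\tag{8}$$

For a side $j$, let $Q_j$ be the closed square having that side as a diagonal. For small $\alpha$, the squares of its four children lie in $Q_j$ and have disjoint interiors. Indeed, the first and last are homothetic copies of $Q_j$ at its corners, and the middle two lie strictly inside it. Consecutive squares lie in non-overlapping right-angled cones, and the other pairs are at positive distance. By induction, the squares at any one level have disjoint interiors, and all descendants of $j$ stay in $Q_j$.

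Let $U$ be the set of lattice points off $\gamma_N$ about which $\gamma_N$ has odd winding number.

### Blocks

For a side $j$ of $\gamma_k$, where $k<N$, let $I_j$ be the part of its parameter interval between the fractions $1/2$ and $9/16$. Let $A_j$ be the set of lattice points within distance $W_k/20$ of the segment $\gamma_k(I_j)$. Then $A_j$ lies in the interior of $Q_j$, and $1\le|A_j|\le\ell_kW_k$.

**Block property.** *Given $\gamma_k$, one value of coin $j$ forces $A_j\subset U$, and the other forces $A_j\cap U=\emptyset$, whatever the remaining coins are.*

To see this, note that the two possible replacements of side $j$ enclose a rhombus. The segment $\gamma_k(I_j)$ lies inside it, at distance at least $(1-\lambda-\frac9{16})\ell_k\sin\alpha\ge0.18W_k$ from both replacements.

By (8), the part of $\gamma_N$ descending from $j$ can be deformed linearly to the chosen replacement without meeting the $W_k/20$-neighbourhood of $\gamma_k(I_j)$. The part descending from any other side can be straightened within its own square. So the winding number is constant on this neighbourhood and depends only on $\gamma_k$ and coin $j$. Flipping that coin changes it by one. This proves the block property.

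### Penalties

For measurable $I\subset[0,1)$, define
$$p_I(v)=\mathrm{length}(\gamma_N)\cdot\mathrm{Leb}\{\tau\in I:|\gamma_N(\tau)-v|\le R+1\},\qquad p=p_{[0,1)} .$$
Then $\|p_I\|_1\le CL\,\mathrm{Leb}(I)$. If $u\in U$ is coupled to $v\notin U$, the segment $[u,v]$ meets $\gamma_N$, so $p(u)\ge1$. Thus (5) applies to $U$ and $p$, and also to their translates by any $o\in\Lambda_L$.

For $X\le L$ and a random penalty $f$ independent of $h$, put
$$\Phi_X(f)=\sum_{o\in\Lambda_X}\mathbb E\,\mathcal C\big(f(\cdot-o)\big),$$
where $\mathbb E$ now averages over all the randomness. Also put
$$M(L)=\sup_{u\in\mathbb Z^2}\ \sum_{v\in u+\Lambda_L}\mathbb E D_{u+\Lambda_{2L}}(v;h).$$

All translated penalties below are supported in $\{3L\le|v|_\infty\le7L\}$. This region is covered by boundedly many boxes $u+\Lambda_L$ with $u+\Lambda_{2L}\subset\Omega$. By (4) and domain monotonicity,
$$\Phi_X(f)\le\sum_{o\in\Lambda_X}\mathbb E\big[f(\cdot-o)\cdot d\big]\le C\,M(L)\,\mathbb E\|f\|_1.\tag{9}$$

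**Proposition 5.** Let $K\ge2$, $N\ge(KJ/\varepsilon)^{4/3}$, $0<t\le J/K$ and $0\le X\le L-4W_0$. Put $B=\varepsilon N^{-1/4}L\,M(L)$. Then
$$\Phi_X(Ktp)\le C_1\log K\,\big[\Phi_{X+4W_0}(tp)+B\big],$$
where $C_1$ depends only on $R$.

*Proof.* Independently of the coins and the field, choose $k$ uniformly in $\{0,\dots,N-1\}$, then $i$ uniformly in $\{1,\dots,n_k\}$, and then a uniform $i$-element set $S$ of sides of level $k$. Put
$$\mathcal A=\bigcup_{j\in S}A_j,\qquad I=\bigcup_{j\in S}I_j .$$

*Step 1: the capacity of the blocks.* Fix an offset $o\in\Lambda_L$, and translate the whole construction by it. Reveal all coins of levels below $k$, together with those in $S$. Let $\pi$ label a site in if it lies in $U$ for all values of the unrevealed coins. Let $\pi$ label it out if it lies outside $U$ for all such values.

For $j\in S$, obtain $\pi_j^0$ by forgetting coin $j$, and $\pi_j^1$ by flipping it. By the block property, Lemma 4 applies conditionally on $k$, $S$ and the coins. We take
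$$\kappa=t/J,\qquad w=\varepsilon(\ell_kW_k)^{-1/2},\qquad s=Kt/W_k.$$
With these choices,
$$\frac{s}{\kappa w}=\frac{KJN^{1/4}}{\varepsilon}\le N,\qquad w|\mathcal A|\le n_k\ell_k\,\varepsilon\sqrt\alpha\le80\,\varepsilon N^{-1/4}L.\tag{10}$$

Let $v_{k,i}$ be the mean of $V_\pi$ given $k$ and $i$, defined in the same way for $i=0$. These numbers increase in $i$, and $v_{k,n_k}=v_{k+1,0}$. By (5), they lie between $0$ and $2\,\mathbb E\,\mathcal C(tp)$.

Flipping a coin preserves the law of the coins. Removing a uniform element of $S$ leaves a uniform set of size $i-1$. Hence
$$\mathbb E\Big[\sum_{j\in S}G_j\ \Big|\ k,i\Big]=2i\,(v_{k,i}-v_{k,i-1})\le2n_k(v_{k,i}-v_{k,i-1}).$$
Averaging over $i$ and $k$ gives a telescoping sum, so
$$\mathbb E\sum_{j\in S}G_j\le\frac4N\,\mathbb E\,\mathcal C(tp).$$
Insert this in Lemma 4, use (10), and sum over offsets using (9). For every $X'\le L$, we obtain
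$$\Phi_{X'}\big(KtW_k^{-1}1_{\mathcal A}\big)\le C\,\Phi_{X'}(tp)+CB.\tag{11}$$

*Step 2: from blocks to arcs.* Condition on $k$, $S$ and the coins, and write $W=W_k$. Let $\bar p_I$ be the average of the translates of $p_I$ by vectors in $\Lambda_W$.

By (8), a parameter $\tau\in I$ can contribute to $\bar p_I(v)$ only if $|\gamma_k(\tau)-v|\le2W$. It contributes through at most $C$ of the translations. The $2W$-neighbourhoods of the segments $\gamma_k(I_j)$ are disjoint, since they lie in the interiors of the squares $Q_j$. So the contributing parameters have measure at most $CW/L$.

It follows that $\bar p_I\le C/W$, and that $\bar p_I$ vanishes outside these neighbourhoods. Their lattice points are covered by the translates of $\mathcal A$ by the vectors of $\lfloor W/40\rfloor\mathbb Z^2$ of length at most $3W$. There are boundedly many such vectors.

Concavity and nonnegativity of $\mathcal C$ give the first inequality below. Monotonicity and subadditivity give the second:
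$$\Phi_X(Ktp_I)\le\Phi_{X+W_0}(Kt\bar p_I)\le C\,\Phi_{X+4W_0}\big(KtW_k^{-1}1_{\mathcal A}\big).\tag{12}$$

*Step 3: from arcs to the whole curve.* A parameter $\tau$ belongs to some $I_j$ of level $k$ exactly when its base-four digits in positions $k+2$ and $k+3$ are $2$ and $0$. Under Lebesgue measure, these events have probability $1/16$, and are independent for levels differing by at least two.

Let $I_{\rm bad}$ be the set of $\tau$ for which fewer than $N/32$ of these events occur. Chebyshev's inequality gives $\mathrm{Leb}(I_{\rm bad})\le C/N$. Since $Kt\le J\le\varepsilon N^{3/4}$, (9) gives
$$\Phi_X(Ktp_{I_{\rm bad}})\le CB.$$

Every $\tau\notin I_{\rm bad}$ belongs to the random set $I$ with probability at least $1/64$. Keeping the curve fixed, take $\lceil64\log K\rceil$ independent copies of $I$. Let $I_{\rm rest}$ be the set of parameters outside $I_{\rm bad}$ that none of the copies covers.

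Each parameter lies in $I_{\rm rest}$ with probability at most $1/K$. So the conditional mean of $Ktp_{I_{\rm rest}}$, given the curve, is at most $tp$. By concavity,
$$\Phi_X(Ktp_{I_{\rm rest}})\le\Phi_X(tp).$$
Subadditivity now gives
$$\Phi_X(Ktp)\le\lceil64\log K\rceil\,\Phi_X(Ktp_I)+\Phi_X(tp)+CB.$$
Combining this with (11) and (12) proves the proposition. ∎

## 5. Proof of Theorem 1

### The surface tension is small

Fix $K=K(R)$ so that $K^{1/8}\ge\max(2,\,C_1\log K)$. Take
$$N=\big\lceil N_1+(KJ/\varepsilon)^{4/3}\big\rceil,\qquad r=\lceil\log_KN\rceil,$$
where $N_1=N_1(R)$ is large. Then $4rW_0=40rN^{-1/2}L\le L/2$.

Apply Proposition 5 successively with $t=J/K,\dots,J/K^r$. This yields
$$\Phi_{L/2}(Jp)\le K^{r/8}\big[\Phi_L(JK^{-r}p)+2B\big].$$
Since $JK^{-r}\le J/N\le\varepsilon N^{-1/4}$, the bracket is at most $CB$ by (9). Also $K^{r/8}\le CN^{1/8}$. Averaging the first inequality of (5) over offsets in $\Lambda_{L/2}$ gives
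$$\mathbb ET\le C\varepsilon N^{-1/8}\,M(L)/L\qquad\text{for all }L\ge5^N.\tag{13}$$

### The boundary influence contracts

We use the identity of [AP]:
$$T=\int_{\mathbb R}\ \sum_{v\in\Lambda_L}D_{\Lambda_{10L}}(v;h+t1_{\Lambda_L})\,dt .$$
To verify it, observe that the integrand is the derivative of the difference between the minus and plus free energies in $\Lambda_{10L}$. This difference tends to $F^{-+}-F^+$ as $t\to+\infty$, and to $F^--F^{+-}$ as $t\to-\infty$.

The average of $h$ over $\Lambda_L$ is independent of the orthogonal part of $h$, and has density at most $|\Lambda_L|^{1/2}/\varepsilon$. Hence, by (13),
$$\sum_{v\in\Lambda_L}\mathbb ED_{\Lambda_{10L}}(v;h)\le\frac{3L}{\varepsilon}\,\mathbb ET\le CN^{-1/8}M(L).$$

The same bound holds around every centre. Cover $\Lambda_{10L}$ by boundedly many boxes $u+\Lambda_L$ with $u\in\Lambda_{10L}$. Each satisfies $u+\Lambda_{10L}\subset\Lambda_{20L}$. For large $N_1$, domain monotonicity therefore gives
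$$M(10L)\le CN^{-1/8}M(L)\le\tfrac1{10}M(L)\qquad(L\ge5^N).$$
Since $M(L)\le18L^2$, there is an integer $L_1$ with
$$5^N\le L_1\le e^{CN},\qquad M(L_1)\le(8e)^{-9}.\tag{14}$$

### Exponential decay

We finish with disagreement percolation, in the spirit of [AHP]. Now let $L$ be arbitrary. Given $h$, sample independent configurations $\sigma,\sigma'$ in $\Lambda_L$ with plus and minus boundary conditions. Independently, declare each pair $\{u,v\}$ open with probability $1-e^{-4\beta J_{uv}}$. A *disagreement path* is a path of open pairs all of whose sites satisfy $\sigma=+1$ and $\sigma'=-1$.

Conditionally on $\sigma+\sigma'$, the nonzero values of $(\sigma-\sigma')/2$ form a zero-field Ising model with couplings $2J_{uv}$ and plus boundary condition. By the Edwards–Sokal coupling, $\frac12D_{\Lambda_L}(v;h)$ is the probability that a disagreement path joins $v$ to $\Lambda_L^c$. The same identity holds in any finite domain.

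Tile the lattice by boxes $u+\Lambda_{L_1}$, and call $u+\Lambda_{2L_1}$ the *double* of such a box. A box whose double lies in $\Lambda_L$ is *bad* if a disagreement path starts in it and exits its double. This event is increasing in $\sigma$ and decreasing in $\sigma'$.

Consider $n$ such boxes whose doubles are more than $2R$ apart. Condition on $h$ and on the spins outside the doubles. By the Markov property and monotonicity, the probability that all $n$ boxes are bad is at most
$$\prod_u\ \sum_{v\in u+\Lambda_{L_1}}D_{u+\Lambda_{2L_1}}(v;h).$$
The factors are independent, so the expectation of this product is at most $M(L_1)^n$.

A disagreement path from $0$ to $\Lambda_L^c$ produces a self-avoiding chain of $n\ge L/(CL_1)-C$ bad boxes. The chain starts at the box containing $0$, and consecutive boxes share a side or a corner. There are at most $8^n$ such chains. Each contains at least $n/9$ boxes whose tile coordinates agree modulo $3$, and their doubles are sufficiently separated. By (14),
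$$m(L)\le8^nM(L_1)^{n/9}\le e^{-n}.$$
Together with $m(L)\le1$, this gives $m(L)\le2e^{-L/(CL_1)}$, and proves Theorem 1. ∎

## 6. Proof of Theorem 2

In this section constants are absolute. Let $\partial A$ denote the edge boundary of $A$ in $\mathbb Z^2$. We use the following estimate from [DW, §2.4], which goes back to Leighton and Shor [LS] and Talagrand [Tal].

> For a square $Q$ of odd side length $\ell\ge5$, with probability at least $1/2$,
> $$\Big|\sum_{v\in A}g_v\Big|\le C(\log\ell)^{3/4}\,|\partial A|\quad\text{for all }A\subset Q.$$

It is proved there for connected sets, and follows for all sets by summing over components.

Fix a small constant $\delta_0$. Choose an odd $\ell\asymp\exp(c\varepsilon^{-4/3})$, with $c$ so small that $C\varepsilon(\log\ell)^{3/4}\le\delta_0$. Take $L$ large with $\ell$ dividing $2L+1$, and tile $\Lambda_L$ by $\ell\times\ell$ cells.

Let $P=\{(i,0):0\le i\le L\}$, and put $k=\lceil C_2\log\ell\rceil$ with $C_2$ large. Let $\mathcal Q$ be the set of cells within $k$ cells, in the maximum norm, of a cell meeting $P$. Its size $n$ satisfies
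$$(L+1)/\ell\le n\le CkL/\ell.$$
With probability at least $2^{-n}$,
$$\Big|\sum_{v\in A}h_v\Big|\le\delta_0|\partial A|\quad\text{for all }A\subset Q,\ Q\in\mathcal Q.\tag{15}$$
Fix such an $h$. We will find a shift $b$, from a small deterministic family, such that the plus and minus ground states for $h+b$ disagree on all of $P$.

### A relaxation

Let $H'_f$ be the Hamiltonian in $\Lambda_L$ with field $f$, with the coupling reduced to $1/2$ on the edges $\{(i,0),(i+1,0)\}$ for $0\le i\le L$. Evaluate the same formula on functions $\varphi\in[-1,1]^{\Lambda_L}$, extended by zero. All minimisations over $\varphi$ below are over this cube.

The configuration $\sigma^t=\operatorname{sign}(\varphi-t)$ has plus boundary values for $t<0$ and minus boundary values for $t>0$. Moreover,
$$H'_f(\varphi)=\frac12\int_{-1}^1H'_f(\sigma^t)\,dt .$$
Comparing with the average of a plus and a minus ground state shows that, if $\varphi$ minimises $H'_f$, then almost every $\sigma^t$ is a ground state. In particular:

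$(*)$ *If a minimiser of $H_f'$ satisfies $|\varphi|<1$ on $P$, then for each of the two boundary conditions some ground state of $H'_f$ equals the boundary value throughout $P$.*

### Step 1: tuning the cells

Let $\varphi^0$ minimise
$$H'_h(\varphi)+\frac1\ell\sum_{Q\in\mathcal Q}\Big|\sum_{v\in Q}\varphi_v\Big|.$$
For $Q\in\mathcal Q$, put
$$e_Q=\sum_{\{u,v\}\subset Q,\ u\sim v}|\varphi^0_u-\varphi^0_v|+\frac1\ell\Big|\sum_{v\in Q}\varphi^0_v\Big|.$$
Then $\max_Q|\varphi^0|\le e_Q$. The $\ell^1$ Poincaré and trace inequalities on a square bound the sum of $|\varphi^0|$ over the boundary sites of $Q$ by $Ce_Q$. So $\varphi^01_Q$ has total variation at most $Ce_Q$. Applying (15) to its level sets gives
$$\Big|\sum_{v\in Q}h_v\varphi^0_v\Big|\le C\delta_0e_Q.$$

Fix a cell meeting $P$. Let $E_j$ be the sum of $e_Q$ over the cells within distance $j$ of it. For $1\le j\le k$, compare $\varphi^0$ with the function obtained by setting it to zero on those cells.

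This change saves at least $E_j/2$ in internal edge terms and penalties. It costs at most $C\delta_0E_j$ in field terms. It costs at most $C(E_j-E_{j-1})$ on edges to the remaining cells, and nothing on edges leaving $\Lambda_L$. For small $\delta_0$, minimality therefore gives $E_j\le C(E_j-E_{j-1})$.

Since $E_k\le Ck^2\ell^2$, a large $C_2$ gives $E_0\le1/2$. Thus $|\varphi^0|\le1/2$ on $P$.

By the subgradient optimality condition, $\varphi^0$ minimises $H'_{h+a}$ for some field $a$ with $|a|\le1/\ell$. This field is constant on each cell of $\mathcal Q$ and zero elsewhere.

### Step 2: discretising the shift

Round $a$ towards zero to a multiple of $\ell^{-2}$, and call the result $a'$. Then $\|a-a'\|_1\le n$. Let $\varphi^1$ minimise
$$H'_{h+a'}(\varphi)+5n\max_P|\varphi|.$$
The function $\varphi^0$ minimises the first term up to an error of $2n$. Hence $5n\max_P|\varphi^1|\le5n/2+2n$, so $|\varphi^1|<1$ on $P$.

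By optimality, $\varphi^1$ minimises $H'_{h+a'+r}$ for some $r$ supported on $P$ with $\|r\|_1\le5n$. Thus $(*)$ applies to this field. At each $v\in P$, the first-order condition gives $|h_v+a'_v+r_v|\le4$, and so $|r_v|\le6$.

Round down, to multiples of $1/4$, the partial sums along $P$ of the positive and negative parts of $r$. Taking differences gives $r'\in(\frac14\mathbb Z)^P$ with $\|r'\|_1\le5n$ and $\|r'\|_\infty\le7$. Every initial partial sum of $r-r'$ has absolute value at most $1/4$.

Put $b=a'+r'$. Let $\sigma$ have constant boundary value $s$. Summation by parts gives
$$H_{h+b}(\sigma)-H'_{h+a'+r}(\sigma)\ \ge\ s\sum_{v\in P}(r_v-r'_v)+\frac14\sum_{i=0}^L|\sigma_{(i,0)}-\sigma_{(i+1,0)}|,$$
with equality if $\sigma=s$ on $P$. By $(*)$, every ground state of $H_{h+b}$ with boundary value $s$ equals $s$ on $P$.

### Step 3: counting

There are at most $(2\ell+1)^n$ choices of $a'$. There are at most $2^{20n}\binom{L+1+20n}{20n}$ choices of $r'$. So $b$ belongs to a deterministic family of at most $\ell^{Cn}$ fields, each satisfying $\|b\|_2^2\le Cn$.

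Let $\mathcal T$ be the set of fields whose plus and minus ground states disagree at $0$. Then $\mathbb P(h\in\mathcal T)=m(L)$. A Gaussian change of measure and the Cauchy–Schwarz inequality give
$$\mathbb P(h+b\in\mathcal T)\le m(L)^{1/2}\exp\big(\|b\|_2^2/(2\varepsilon^2)\big).$$
Summing over the family, we obtain
$$2^{-n}\le\ell^{Cn}\,e^{Cn/\varepsilon^2}\,m(L)^{1/2}.$$
Therefore, for small $\varepsilon$ and arbitrarily large $L$,
$$m(L)\ge\exp\Big(-C\,\frac{L\log\ell}{\ell}\,\big(\log\ell+\varepsilon^{-2}\big)\Big)\ge e^{-L/\sqrt\ell}.$$
Hence $\xi\ge\sqrt\ell$. Theorem 1 gives $\xi\le L_*$, which completes the proof. ∎
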